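\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}[section]
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand\bR{\mathbb{R}}
\newcommand\bZ{\mathbb{Z}}
\newcommand\cF{\mathcal{F}}
\newcommand\ep{\varepsilon}

\begin{document}

\title[Stochastic porous medium equations]
{On H\"older continuity of solutions of stochastic porous medium equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that solutions of stochastic porous medium equations are
H\"older continuous, in any dimension and for multiplicative noise
that may be rough in space. For space-time white noise on an interval
we find the optimal exponents: $1/(m+1)$ in space and $1/(m+3)$ in time.
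\end{abstract}

\maketitle

\section{Introduction}

Solutions of the porous medium equation need not be smooth, because
the diffusion switches off where the solution vanishes. The basic
regularity theorem for this equation says that they are H\"older
continuous. It is due to \cite{CF} and \cite{DF}; for solutions
that change sign see \cite{Li}.

For the stochastic equation there is an extensive solvability theory
(\cite{KR}, \cite{BDR}, \cite{DGG19}), but regularity has mostly been
measured in integral norms. When the noise is regular in space,
boundedness is proved in \cite{DG} and optimal Sobolev regularity
in \cite{BGW}. For rougher noise, \cite{TW} gives a priori bounds
in $L_1$-based spaces. Continuity is proved in \cite{Ge} for noise
that is linear in the solution and has finitely many smooth modes,
so that an exponential substitution removes it.

The work closest to ours is \cite{DGG21}, where solutions are constructed
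on an interval for multiplicative space-time white noise. There
$|u|^{(m-1)/2}u$ is estimated in $L_2$-based Sobolev spaces of order
less than $1/2$, which just fail to embed into $C$. As far as we know,
continuity of solutions has remained open for general nonlinear
multiplicative noise, even if it is smooth in space, and for white
noise, even if it is additive. The H\"older estimates for SPDEs in
\cite{DMH}, \cite{HWW}, \cite{OW1}, and \cite{ASV} require uniform
ellipticity.

Here we prove H\"older continuity in both situations. The estimate holds
up to the boundary, its constant has all moments, and for positive times
it does not depend on the initial data. The noise coefficient is only
measurable. For white noise we show that
$|u|^{(m-1)/2}u$ is H\"older continuous in $x$ of every order less than
$1/2$, and that the resulting exponents for $u$ cannot be improved near
any of its zeros.

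Our starting point is the way SPDEs with VMO coefficients are
treated in \cite[Lemma 5.1]{Kr}. The whole noise is given to a stochastic
heat equation, whose solution is then subtracted. What remains has no
stochastic integral and is studied for each $\omega$ by deterministic
means, so the coefficients never have to be frozen inside a stochastic
estimate. A degenerate equation has no preferred conductivity. We
therefore subtract the solutions of the heat equations with {\em all\/}
conductivities $\kappa=2^j$, and choose among them after $\omega$, the
point, and the scale have been fixed. This choice is not adapted, which
does no harm in a pathwise argument. The conclusion is that $u$ has the
modulus of continuity of the linear solution with $\kappa=|u|^{m-1}$.

Families of linear solutions indexed by the conductivity were used
earlier in \cite{OW2}, and linear solutions also serve as models in
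\cite{TW}. The derivation of estimates from Liouville theorems follows
\cite{Si} and \cite{PQS}. Lemma \ref{lemma holder} is a version of the
deterministic theorem, and for $d\geq2$ we prove it by the method of
\cite{DF}.

We now fix the setting. On a complete probability space with a filtration
$(\cF_t)$ satisfying the usual conditions, let $w^1,w^2,\dots$ be
independent $(\cF_t)$-Wiener processes. Take $m>1$, $T\in(0,\infty)$,
and a bounded domain $D\subset\bR^d$ with smooth boundary. Write
$r^{[k]}=|r|^{k-1}r$ and $\Phi(r)=r^{[m]}/m$. The equation is
\begin{equation}\label{main}
du_t=\Delta\Phi(u_t)\,dt+g^k_t\,dw^k_t\quad\text{in }(0,T)\times D,
\qquad u=0\quad\text{on }\partial D,
\end{equation}
with summation in $k$. The factor $1/m$ is only a normalization.
The processes $g^k$ may depend on $u$ in any adapted way.

\section{Main results}

Set
$$
n=\frac{m+1}{2},\qquad b=\frac{n}{m-1}.
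$$
We write $(\cdot,\cdot)$ for the integral of a product in $x$, and $N$
for various constants. Let $e_k$ and $\mu_k$ be the orthonormal Dirichlet
eigenfunctions and the eigenvalues of $-\Delta$ in $D$. The norm in
$H^{-1}$ is given by $\|f\|_{-1}^2=\sum_k\mu_k^{-1}(f,e_k)^2$.

Let $u_0$ be an $\cF_0$-measurable element of $H^{-1}$. A {\em solution\/}
of \eqref{main} is a predictable function $u$ that belongs to
$L_{m+1}((0,T)\times D)$ almost surely and has the following property.
For every $\phi\in C^\infty(\bar D)$ vanishing on $\partial D$, almost
surely, for almost all $t$,
\begin{equation}\label{weak}
(u_t,\phi)=(u_0,\phi)+\int_0^t(\Phi(u_s),\Delta\phi)\,ds
+\int_0^t(g^k_s,\phi)\,dw^k_s .
\end{equation}

\begin{assumption}\label{noise}
The $g^k$ are predictable $L_1(D)$-valued processes. There are constants
$K$ and $q\in(1,\infty)$ such that
$$
\gamma_0:=1-d(1-1/q)>0,\qquad
\sum_k(g^k_t,\phi)^2\leq K^2\|\phi\|_{L_q}^2
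$$
for all $\omega$, $t$, and bounded Borel $\phi$.
\end{assumption}

Here are three examples. If $|g|_{\ell_2}$ is bounded, any $\gamma_0<1$
is admissible. A bounded predictable multiple of a noise with spatial
covariance $|x-y|^{-\beta}$, $0<\beta<2\wedge d$, has
$\gamma_0=1-\beta/2$ by the Hardy--Littlewood--Sobolev inequality.
If $d=1$, a bounded multiple of space-time white noise, that is,
$g^k=\sigma e_k$, has $\gamma_0=1/2$.

For $\ep\in[0,1]$ put
$$
a_\ep(r)=(\ep^2+r^2)^{(m-1)/2},\quad
\Phi_\ep(r)=\int_0^ra_\ep,\quad \Psi_\ep(r)=\int_0^ra_\ep^{1/2},
$$
so that $\Phi_0=\Phi$ and $\Psi_0(r)=r^{[n]}/n$. If
$\kappa=a_\ep(r)\vee a_\ep(r')$, then $\kappa\geq(|r-r'|/2)^{m-1}$ and
\begin{equation}\label{elem}
|\Phi_\ep(r)-\Phi_\ep(r')|\asymp\kappa|r-r'|,\qquad
|\Psi_\ep(r)-\Psi_\ep(r')|\asymp\kappa^{1/2}|r-r'|,
\end{equation}
with constants depending only on $m$. Indeed, $a_\ep\leq\kappa$ between
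$r$ and $r'$, and $a_\ep\geq2^{1-m}\kappa$ on a quarter of that segment.

For $X=(t,x)$, $Y=(s,y)$, and $\kappa\geq0$ let
$$
\rho_\kappa(X,Y)=|x-y|+\sqrt{\kappa|t-s|}.
$$
Given $\gamma\in(0,1)$ and $\iota\in\{0,1\}$, denote by
$[u]_{\ep,\iota}$ the least $S$ such that, for all
$X,Y\in(0,T]\times\bar D$,
\begin{equation}\label{semi}
\begin{gathered}
(\iota+t\wedge s)^b\,\kappa^{1/2}|u(X)-u(Y)|\leq S\rho_\kappa^\gamma(X,Y),\\
\text{where}\quad\kappa=a_\ep(u(X))\vee a_\ep(u(Y)).
\end{gathered}
\end{equation}
The usual H\"older seminorm in $x$ is denoted by $[\,\cdot\,]_{C^\gamma}$.

Finally, $\alpha_*=\alpha_*(d,m)\in(0,1]$ is the exponent of the equation
without noise from Lemma \ref{lemma holder}. For $d=1$ it equals $1/m$.

\begin{theorem}\label{theorem main}
Let Assumption \ref{noise} hold and let $u$ be a solution of
\eqref{main}. Take $0<\gamma<\gamma_0\wedge n\alpha_*$, $p\geq1$,
and $\delta>0$.

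(i) Almost surely $u$ has a version that is continuous on
$(0,T]\times\bar D$ and vanishes on $\partial D$. Moreover,
$$
\big(E[u]_{0,0}^p\big)^{1/p}\leq N(1+K)^{1+\delta}.
$$

(ii) If $u_0\in C(\bar D)$ vanishes on $\partial D$ and
$[u_0^{[n]}]_{C^\gamma}\leq K$, then this version is continuous on
$[0,T]\times\bar D$ and
$$
\big(E[u]_{0,1}^p\big)^{1/p}\leq N(1+K)^{1+\delta}.
$$

In both cases $N$ depends only on $m,D,T,q,\gamma,p$, and $\delta$.
\end{theorem}

\begin{remark}\label{remark exp}
If $S=[u]_{\ep,\iota}<\infty$, then \eqref{elem} gives
\begin{equation}\label{cons}
\begin{gathered}
N^{-1}|u(t,x)-u(t,y)|^n\leq|\Psi_\ep(u(t,x))-\Psi_\ep(u(t,y))|
\leq\frac{S|x-y|^\gamma}{(\iota+t)^{b}},\\
|u(t,x)-u(s,x)|^{1+(1-\gamma)(m-1)/2}
\leq\frac{NS|t-s|^{\gamma/2}}{(\iota+t\wedge s)^{b}} .
\end{gathered}
\end{equation}
Thus the solution in Theorem \ref{theorem main} is H\"older continuous
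in $x$ and $t$ with exponents
$$
\frac{2\gamma}{m+1}\qquad\text{and}\qquad\frac{\gamma}{2+(1-\gamma)(m-1)},
$$
respectively. Taking $y\in\partial D$ we also get
$|u(t,x)|\leq NS^{1/n}t^{-1/(m-1)}$, whatever $u_0$ is.
For $d=1$ we have $n\alpha_*>1/2$. Hence for white noise every
$\gamma<1/2$ is allowed, and the exponents approach $1/(m+1)$ and $1/(m+3)$.
\end{remark}

\begin{remark}
For $d\geq2$ the number $\alpha_*$ is not explicit, and we make no claim
of optimality. Fast diffusion and noise containing $Du$ are not treated.
\end{remark}

Theorem \ref{theorem main} is proved in Section \ref{section proof}.
Section \ref{section stab} contains the stability lemma used to justify
approximations. In Section \ref{section heat} we estimate the family of
heat equations, and in Section \ref{section zero} we prove a Liouville
theorem for the equation without noise. The two are combined in
Section \ref{section apriori}.

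The remaining results of this section concern white noise with a
coefficient that may be unbounded:
\begin{equation}\label{white}
D=(0,1),\qquad g^k_t(x)=\sigma(t,x,u_t(x))e_k(x).
\end{equation}
We assume that $\sigma$ is a Borel function and that, for some
$\nu\in(0,n)$,
$$
|\sigma(t,x,r)|\leq K(1+|r|^\nu).
$$
We also assume that $u_0$ is nonrandom, $u_0^{[n]}\in C^{1/2}([0,1])$,
and $u_0(0)=u_0(1)=0$. For existence of solutions when $\sigma$ is
continuous, see \cite{DGG21}. The borderline growth $\nu=n$, which is
allowed there with a small constant, is not covered here.

\begin{theorem}\label{theorem white}
Every solution of \eqref{main}, \eqref{white} has a version that is
continuous on $[0,T]\times[0,1]$, vanishes for $x=0,1$, and satisfies
$E[u]_{0,1}^p<\infty$ for all $\gamma<1/2$ and $p\geq1$. In particular,
$u$ is H\"older continuous in $x$ of every order less than $1/(m+1)$
and in $t$ of every order less than $1/(m+3)$.
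\end{theorem}

\begin{proof}
We use the variational theory of \cite{KR} in the triple
$L_{m+1}\subset H^{-1}\subset L_{m+1}^*$. It provides It\^o's formula
for $\|\cdot\|_{-1}^2$, and existence of solutions when $g$ is a given
bounded predictable process with values in $\ell_2(H^{-1})$. Note that
$\sum_k\|fe_k\|_{-1}^2=\sum_j\mu_j^{-1}\|fe_j\|_{L_2}^2\leq\|f\|_{L_2}^2$.

For $R\geq1$ let $v^R$ be the solution of \eqref{main} with initial value
$u_0$ and with $g^kI_{|u|\leq R}$ in place of $g^k$. Fix
$\nu'\in(\nu,n)$. By Theorem \ref{theorem main}, $v^R$ is continuous and,
for every $p$,
\begin{equation}\label{tail}
E[v^R]_{0,1}^p\leq NR^{p\nu'},\qquad
P(\sup|v^R|\geq R/2)\leq NR^{-p(n-\nu')} .
\end{equation}
The second bound follows from the first and \eqref{cons}.

Let $\tau_R$ be the first time at which $\sup_x|v^R_t|\geq R/2$. The drift
of $\|u_t-v^R_t\|_{-1}^2$ is at most
$$
\int_0^1\big[\sigma^2(t,x,u)I_{|u|>R}
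-2(\Phi(u)-\Phi(v^R))(u-v^R)\big]\,dx .
$$
If $t<\tau_R$ and $|u|>R$, the subtracted term is at least
$N^{-1}|u|^{m+1}$. Since $2\nu<m+1$, the drift is nonpositive before
$\tau_R$ once $R\geq R_0(m,K,\nu)$. A nonnegative local supermartingale
starting at zero vanishes. Therefore $u=v^R$ up to time $\tau_R\wedge T$.

Let $J$ be the first $j$ such that $2^j\geq R_0$ and
$\sup|v^{2^j}|<2^{j-1}$. By \eqref{tail}, $P(J\geq j)$ decays faster
than any power of $2^{-j}$. We have $u=v^{2^J}$, and hence
$$
E[u]_{0,1}^p\leq\sum_j\big(E[v^{2^j}]_{0,1}^{2p}\big)^{1/2}
P(J=j)^{1/2}<\infty.\qedhere
$$
\end{proof}

Boundedness of solutions removes the smallness condition that the usual
monotonicity argument imposes on $\sigma$.

\begin{corollary}
Suppose in addition that for every $R$ there is $K_R$ such that
$$
|\sigma(t,x,r)-\sigma(t,x,r')|\leq K_R|r^{[n]}-(r')^{[n]}|
\quad\text{for }|r|,|r'|\leq R.
$$
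Then pathwise uniqueness holds for \eqref{main}, \eqref{white}.
\end{corollary}

\begin{proof}
Take two solutions $u,u'$ and stop when one of them reaches $R$ in
absolute value. By Theorem \ref{theorem white} these times exhaust
$[0,T]$ as $R\to\infty$. Put $v=u-u'$ and $f=\Phi(u)-\Phi(u')$.
By \eqref{elem},
$$
f^2+|\sigma(t,x,u)-\sigma(t,x,u')|^2\leq N_Rfv .
$$
For $\mu>0$ let $Y=\sum_k(\mu+\mu_k)^{-1}(v,e_k)^2$. Since
$\sum_k(\mu+\mu_k)^{-1}e_k^2\leq\mu^{-1/2}$, the drift of $Y$ is at most
$$
-2(f,v)+2\mu^{1/2}\|f\|_{L_2}Y^{1/2}+N_R\mu^{-1/2}(f,v).
$$
For $\mu=N_R^2$ this is at most $N_R\mu Y$. Gronwall's inequality gives
$Y=0$.
\end{proof}

The next theorem shows that the exponents are optimal. Note that it
always applies at the points of the lateral boundary.

\begin{theorem}\label{theorem sharp}
In the setting of Theorem \ref{theorem white}, let $\inf|\sigma|>0$.
Almost surely the following holds in every neighborhood of every zero
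$(t_0,x_0)\in(0,T)\times[0,1]$ of $u$. The function $u$ is not
$\alpha$-H\"older in $x$, uniformly in $t$, for any $\alpha>1/(m+1)$.
It is not $\beta$-H\"older in $t$, uniformly in $x$, for any
$\beta>1/(m+3)$.
\end{theorem}

\begin{proof}
Fix a rational $\delta>0$ and $\phi\in C_0^\infty(0,1)$ with
$\int\phi=0$ and $\int\phi^2=1$. For $r=2^{-j}$ and $0\leq i<2^j$ put
$$
\lambda=r^{1/(m+1)},\qquad\tau=\lambda^{m+3+2\delta},\qquad
\phi_{ji}(x)=r^{-1}\phi(x/r-i).
$$
Let $M^{ji}$ be the stochastic integral in \eqref{weak} with
$\phi_{ji}$ as test function. On an interval $I=[l\tau,(l+1)\tau]$,
$l=0,1,\dots$, contained in $[0,T]$, its quadratic variation grows by at least
$N^{-1}\tau/r=N^{-1}\lambda^{2+2\delta}$. A time change and the small
ball estimate for Brownian motion yield
$$
P\big(\operatorname{osc}_IM^{ji}\leq\lambda^{1+5\delta/4}\big)
\leq N\exp(-\lambda^{-\delta/2}/N).
$$
The number of pairs $(i,l)$ is bounded by a power of $1/\lambda$. By the
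Borel--Cantelli lemma, almost surely for all large $j$ and all $i,l$,
\begin{equation}\label{osc}
\operatorname{osc}_IM^{ji}>\lambda^{1+5\delta/4}.
\end{equation}

Fix $\omega$ such that this holds for every rational $\delta$. Suppose
that one of the two H\"older conditions holds near a zero $(t_0,x_0)$.
Choose $\delta$ so that $1+2\delta$ is less than $\alpha(m+1)$ or
$\beta(m+3)$, respectively. For large $j$ choose $i,l$ such that the
rectangle $I\times[ir,(i+1)r]$ contains $(t_0,x_0)$. In either case,
with $C$ independent of $j$,
$$
|(u_t-u_s,\phi_{ji})|\leq C\lambda^{1+2\delta},\qquad s,t\in I.
$$
In the first case this uses $\int\phi=0$. By Theorem
\ref{theorem white}, $|u|\leq C\lambda^{1-\delta/(2m)}$ on the rectangle.
Therefore
$$
\int_I|(\Phi(u_s),\phi_{ji}'')|\,ds
\leq C\tau r^{-2}\lambda^{m-\delta/2}=C\lambda^{1+3\delta/2}.
$$
Now \eqref{weak} contradicts \eqref{osc} for large $j$.
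\end{proof}

\section{An energy inequality and stability}\label{section stab}

This section is deterministic. Let $G$ be a smooth bounded domain.
Here $e_k$, $\mu_k$, and $H^{-1}$ refer to $G$. For integrable $v,f$ on
$(0,T)\times G$ and $v_0\in H^{-1}$, we write
\begin{equation}\label{int}
v=v_0+\Delta_G\int f
\end{equation}
if $(v_t,e_k)=(v_0,e_k)-\mu_k\int_0^t(f_s,e_k)\,ds$ for all $k$ and almost
all $t$. For $f\in C(\bar G)$ let $\Pi f$ be the harmonic function in $G$
with the same boundary values.

\begin{lemma}\label{lemma energy}
(i) If \eqref{int} holds with $v\in L_{m+1}$ and $f\in L_{(m+1)/m}$, then
$$
\int_0^T(f_t,v_t)\,dt\leq\tfrac12\|v_0\|_{-1}^2 .
$$

(ii) If $v,f$ are continuous on $[0,T]\times\bar G$ and
$\partial_tv=\Delta f$ in the sense of distributions in $(0,T)\times G$,
then $v=v_0+\Delta_G\int(f-\Pi f)$.
\end{lemma}

\begin{proof}
(i) For each $k$ we have
$\int_0^T(f_t,e_k)(v_t,e_k)\,dt\leq(2\mu_k)^{-1}(v_0,e_k)^2$.
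Multiply by $e^{-\delta\mu_k}$ and sum over $k$. This gives the assertion
with $f$ replaced by its image under the Dirichlet heat semigroup at time
$\delta$. That image tends to $f$ in $L_{(m+1)/m}$ as $\delta\downarrow0$.

(ii) The function $F_t=\int_0^t(f_s-\Pi f_s)\,ds$ is continuous in
$\bar G$, vanishes on $\partial G$, and satisfies $\Delta F_t=v_t-v_0$.
By the maximum principle it is the solution of this Dirichlet problem.
Hence $(v_t-v_0,e_k)=-\mu_k(F_t,e_k)$.
\end{proof}

\begin{lemma}\label{lemma stab}
Let $u,u^j\in L_{m+1}((0,T)\times G)$, let $\ep_j\to\ep$ in $[0,1]$, and
suppose that
$$
u-u^j+y^j=v^j_0+\Delta_G\int\big(\Phi_\ep(u)-\Phi_{\ep_j}(u^j)+\hat y^j\big).
$$
If $v^j_0\to0$ in $H^{-1}$ and $y^j,\hat y^j\to0$ uniformly, then
$u^j\to u$ in $L_{m+1}$.
\end{lemma}

\begin{proof}
Put $\chi_j=\|u-u^j\|_{L_{m+1}}$ and
$f^j=\Phi_{\ep_j}(u)-\Phi_{\ep_j}(u^j)$. By \eqref{elem},
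$$
\int_0^T(f^j,u-u^j)\,dt\geq N^{-1}\chi_j^{m+1},\qquad
\|f^j\|_{L_{(m+1)/m}}\leq N(1+\chi_j^m),
$$
where $N$ may depend on $u$. Also $\Phi_{\ep_j}(u)\to\Phi_\ep(u)$ in
$L_{(m+1)/m}$ by dominated convergence. Lemma \ref{lemma energy} (i) now
gives $\chi_j^{m+1}\leq o(1)(1+\chi_j+\chi_j^m)$, so $\chi_j\to0$.
\end{proof}

We will use the following classical fact \cite[Section V.6]{LSU}. Let
$\ep>0$, let $f$ be smooth on $[0,T]\times\bar G$, and let smooth data on
the parabolic boundary satisfy the first order compatibility condition.
Then the equation $\partial_tu=\Delta\Phi_\ep(u)+f$ has a solution with
these data that is Lipschitz on $[0,T]\times\bar G$ and smooth inside.
If $f=0$, it obeys the maximum principle. We call such solutions classical.

\section{Case of the heat equation}\label{section heat}

Fix $\gamma\in(0,\gamma_0)$ and $\eta\in(0,1/2)$. Let $B\subset\bR^d$ be
a ball. For a family of functions $z=(z^\kappa)$,
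$\kappa\in2^{\bZ}$, put
$$
\|z\|_B=\sup_\kappa\,(1+\kappa)^{-\eta}\,
\sup\frac{\kappa^{1/2}|z^\kappa(X)-z^\kappa(Y)|}{\rho_\kappa^\gamma(X,Y)} .
$$
The inner supremum is over $X,Y\in(-\infty,T]\times B$ with
$0<\rho_\kappa(X,Y)\leq1$. We extend $g$ by zero outside $(0,T)\times D$.

\begin{lemma}\label{lemma heat}
Under Assumption \ref{noise} there are continuous random fields
$z^\kappa$ on $\bR^{d+1}$, vanishing for $t\leq0$, such that
\begin{equation}\label{heat}
dz^\kappa_t=\kappa\Delta z^\kappa_t\,dt+g^k_t\,dw^k_t
\end{equation}
in the sense of distributions on $\bR^d$. For every $p\geq1$ they satisfy
$E\|z\|_B^p\leq NK^p$, where $N=N(d,q,T,B,\gamma,\eta,p)$.
\end{lemma}

\begin{proof}
Let $h_t$ be the kernel of $e^{t\Delta}$ on $\bR^d$, with $h_t=0$ for
$t\leq0$. Define
$$
z^\kappa_t(x)=\int_0^\infty\big(g^k_s,h_{\kappa(t-s)}(x-\cdot)\big)\,dw^k_s,
\qquad Z^\kappa(t,x)=\kappa^{1/2}z^\kappa_{t/\kappa}(x).
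$$
Equation \eqref{heat} follows from the stochastic Fubini theorem.

The squares of the $L_q$-norms of $h_t$, $Dh_t$, and $\partial_th_t$ are
constant multiples of $t^{\gamma_0-1}$, $t^{\gamma_0-2}$, and
$t^{\gamma_0-3}$. Since $0<\gamma_0<1$, it follows that
$$
\int_{\bR}\|h_{t-r}(x-\cdot)-h_{s-r}(y-\cdot)\|_{L_q}^2\,dr
\leq N\rho_1^{2\gamma_0}(X,Y),
$$
first when $\rho_1(X,Y)=1$ and then in general by scaling. By the
Burkholder--Davis--Gundy inequality,
$$
E|Z^\kappa(X)-Z^\kappa(Y)|^p\leq NK^p\rho_1^{p\gamma_0}(X,Y),
$$
with $N$ independent of $\kappa$.

We may assume that $p(\gamma_0-\gamma)>d+2$ and $p\eta>1$. By
Kolmogorov's theorem $Z^\kappa$ has a continuous version. Its
$\gamma$-H\"older seminorm with respect to $\rho_1$, on a parabolic
cylinder of size comparable to $\ell$, has $p$th moment at most
$NK^p\ell^{p(\gamma_0-\gamma)}$.

Take $\ell=1\wedge\kappa^{1/2}$. Cover $[0,\kappa T]\times B$ by at most
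$N(1\vee\kappa)\ell^{-d}$ such cylinders, so that any two points at
distance at most $\ell$ lie in one of them. Let $V_\kappa$ be the largest
of the corresponding seminorms. Then
$$
EV_\kappa^p\leq NK^p(1\vee\kappa)\ell^{p(\gamma_0-\gamma)-d}\leq NK^p\kappa .
$$
If $\kappa<1$, then $|Z^\kappa|\leq NV_\kappa\ell^\gamma$ on
$[0,\kappa T]\times B$, because $Z^\kappa(0,\cdot)=0$. This controls pairs
at distance greater than $\ell$. Negative times can be replaced by zero.
So, for every $\kappa$, the inner supremum in the definition of $\|z\|_B$
is at most $NV_\kappa$. Hence
$$
E\|z\|_B^p\leq NK^p\sum_{\kappa\in2^{\bZ}}\kappa(1+\kappa)^{-p\eta}
\leq NK^p.\qedhere
$$
\end{proof}

\section{Case of zero noise}\label{section zero}

Let $Q_r=(-r^2,0]\times B_r$, where $B_r$ is the ball of radius $r$
centered at the origin. We recall two facts about
$\partial_tv=\operatorname{div}(ADv)$ with a measurable scalar coefficient
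$\theta\leq A\leq\theta^{-1}$ (see \cite[Chapter III]{LSU} and \cite{Tr}).

(a) Solutions in $Q_1$ with $|v|\leq1$ are H\"older continuous in
$Q_{1/2}$, with exponent and constant depending only on $d$ and $\theta$.

(b) If $\vartheta\in(0,1/4]$ and $v\geq0$ is a supersolution in $Q_1$,
then the integral of $v$ over $(-1/4,-2\vartheta^2)\times B_{1/2}$ is at
most $N(d,\theta,\vartheta)\inf_{Q_\vartheta}v$.

\begin{lemma}\label{lemma holder}
There is $\alpha_*=\alpha_*(d,m)\in(0,1]$, equal to $1/m$ for $d=1$, with
the following property. Let $\ep\in(0,1]$, and let $h$ be a smooth solution
of $\partial_th=\Delta\Phi_\ep(h)$ in $Q_1$ with $|h|\leq1$. Then for
$0<\alpha<\alpha_*$
\begin{equation}\label{det}
|h(t,x)-h(t,y)|\leq N(d,m,\alpha)|x-y|^\alpha,\qquad(t,x),(t,y)\in Q_{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Write $a=a_\ep(h)$ and note that $a\leq N$.

{\em Case $d=1$.} The function $v=(\Phi_\ep(h))_x$ satisfies
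$v_t=(av_x)_x$. Take an integer $p\geq1$ and a cutoff function
$0\leq\zeta\leq1$ that equals $1$ on $Q_{1/2}$ and vanishes near the
parabolic boundary of $Q_1$. Put
$$
I=\int av^{2p-2}v_x^2\zeta^{2p+2}dx,\quad
J=\int(v\zeta)^{2p}dx,\quad Y=\int(v\zeta)^{2p+2}dx .
$$
Testing the equation with $v^{2p-1}\zeta^{2p+2}$ gives
$$
\frac{d}{dt}\int v^{2p}\zeta^{2p+2}dx+I\leq N_1J .
$$
In $Y$ write one factor $v$ as $(\Phi_\ep(h))_x$ and integrate by parts.
Since $|\Phi_\ep(h)|\leq a|h|\leq Na^{1/2}$, we get
$Y\leq N(IY)^{1/2}+N(JY)^{1/2}$, that is, $Y\leq N(I+J)$. Together with
$J\leq NY^{p/(p+1)}$ this yields $N_1J\leq I+N$. Thus
$\int v^{2p}\zeta^{2p+2}dx\leq N$ for all $t$. By H\"older's inequality
and \eqref{elem},
$$
|h(t,x)-h(t,y)|^m\leq N|x-y|^{1-1/(2p)}\quad\text{in }Q_{1/2}.
$$
Since $p$ is arbitrary, \eqref{det} follows.

{\em Case $d\geq2$.} We first show that there is $\mu=\mu(d,m)>0$ such that
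\begin{equation}\label{mass}
|\{h<1/2\}\cap Q_{1/2}|\leq\mu\quad\Longrightarrow\quad
h\geq1/4\ \text{ in }Q_{1/4}.
\end{equation}
Let $k_j=1/4+2^{-j-2}$ and $Y_j=|\{h<k_j\}\cap Q_{k_j}|$. Let $\zeta_j$ be
a standard cutoff function for $Q_{k_j}$ equal to $1$ on $Q_{k_{j+1}}$.
Testing the equation with $-(k_j-h)_+\zeta_j^2$ gives
$$
\sup_t\int(k_j-h)_+^2\zeta_j^2\,dx
+\iint a|D(k_j-h)_+|^2\zeta_j^2\,dxdt\leq N4^jY_j .
$$
Put $v_j=(k_j-h)_+\wedge(k_j-k_{j+1})$. Where $Dv_j\neq0$ we have
$h\geq1/4$, and so $a\geq4^{1-m}$. The parabolic Sobolev inequality now
gives
$$
\iint(v_j\zeta_j)^{2+4/d}\,dxdt\leq N(4^jY_j)^{1+2/d}.
$$
Hence $Y_{j+1}\leq N^{j+1}Y_j^{1+2/d}$. If $Y_0$ is small, then
$Y_j\to0$, which proves \eqref{mass}. The same statement holds for $-h$.

Choose $\vartheta\in(0,1/4]$ with $2\vartheta^2|B_{1/2}|\leq\mu/2$. We
claim that, for some $\lambda=\lambda(d,m)\in(1/2,1)$,
\begin{equation}\label{alt}
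\text{either }|h|\geq1/4\text{ in }Q_\vartheta,\qquad
\text{or }|h|\leq\lambda\text{ in }Q_\vartheta.
\end{equation}
If the first alternative fails, then by \eqref{mass} both $\{h<1/2\}$ and
$\{h>-1/2\}$ meet $Q_{1/2}$ in measure greater than $\mu$. The function
$1-(2h-1)_+$ is a nonnegative supersolution of the uniformly parabolic
equation with $A=a_\ep(h\vee\frac12)$, and it equals $1$ on $\{h<1/2\}$.
By (b) it is bounded away from zero in $Q_\vartheta$. Arguing in the same
way with $-h$, we obtain the second alternative.

Let $r=\vartheta\lambda^{(m-1)/2}$ and
$h_j(t,x)=\lambda^{-j}h(\vartheta^{2j}t,r^jx)$. This function solves the
equation with $\ep\lambda^{-j}$ in place of $\ep$. Let $J$ be the first
$j$ for which either $\ep\lambda^{-j}>\lambda$ or the first alternative
in \eqref{alt} holds for $h_j$. By induction, $|h_j|\leq1$ in $Q_1$ and
$\ep\lambda^{-j}\leq1$ for $j\leq J$. The equation for $h_J$ is uniformly
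parabolic in $Q_\vartheta$, with constants depending only on $d$ and $m$.
By (a), for some $\alpha_1=\alpha_1(d,m)\in(0,1)$,
$$
|h_J(0,x)-h_J(0,0)|\leq N|x|^{\alpha_1},\qquad|x|<1.
$$
We use this for $|x|<r^J$ in the original variables. For
$r^{j+1}\leq|x|<r^j$ with $j<J$, we use $|h|\leq\lambda^j$. The result is
$$
|h(0,x)-h(0,0)|\leq N|x|^{\alpha_*},\qquad
\alpha_*=\alpha_1\wedge\frac{\log\lambda}{\log r}.
$$
Translations and a parabolic dilation give \eqref{det}.
\end{proof}

\begin{lemma}\label{lemma liouville}
Let $\ep\in[0,1]$, $0<\alpha<\alpha_*$, and $\alpha(m-1)<2$. Let $h$ be a
continuous function on $(-\infty,0]\times\bR^d$ that satisfies
$\partial_th=\Delta\Phi_\ep(h)$ in the sense of distributions. Suppose
that for all large $R$
$$
|h|\leq N_0R^\alpha\quad\text{in}\quad
C_R:=(-R^{2-\alpha(m-1)},0]\times B_R .
$$
Then $h$ is constant.
\end{lemma}

\begin{proof}
We first extend \eqref{det} to distributional solutions $v\in C(\bar Q_1)$
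with $|v|\leq1/2$ and with parameter $\ep'\in[0,1/2]$. Take
$\ep_j\downarrow\ep'$ with $\ep_j>0$. Let $v^j$ be classical solutions in
$Q_1$, with parameter $\ep_j$, whose data converge to $v$ uniformly on the
parabolic boundary. Compatibility can be arranged by a uniformly small
change of the data near $t=-1$. By Lemma \ref{lemma energy} (ii),
Lemma \ref{lemma stab} applies with
$\hat y^j=\Pi(\Phi_{\ep_j}(v^j)-\Phi_{\ep'}(v))$. So $v^j\to v$ in
$L_{m+1}$. For large $j$ the functions $v^j$ satisfy \eqref{det}, and
therefore so does $v$.

Now fix $(t_0,x_0)$ and $\alpha'\in(\alpha,\alpha_*)$. Put
$M=2(1+N_0)R^\alpha$. For large $R$ the preceding paragraph applies to
$$
v(t,x)=M^{-1}h(t_0+M^{1-m}R^2t/4,\ x_0+Rx/2),\qquad\ep'=\ep/M .
$$
Hence $|h(t_0,x)-h(t_0,x_0)|\leq NR^{\alpha-\alpha'}|x-x_0|^{\alpha'}$.
Letting $R\to\infty$, we see that $h$ is independent of $x$. By the
equation it is also independent of $t$.
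\end{proof}

\section{A priori estimates in the general case}\label{section apriori}

Fix a ball $B\supset\bar D$. The next lemma is deterministic. Its
hypothesis \eqref{sub} is what remains of an SPDE after the solution of
\eqref{heat} is subtracted.

\begin{lemma}\label{lemma apriori}
Let $0<\gamma<1\wedge n\alpha_*$, $\eta\in(0,1/2)$, $\iota\in\{0,1\}$, and
$\ep\in(0,1]$. Let $u$ be a Lipschitz function on $[0,T]\times\bar D$ that
vanishes on $\partial D$. Suppose that for every $\kappa\in2^{\bZ}$ there
is a continuous function $z^\kappa$ such that
\begin{equation}\label{sub}
\partial_t(u-z^\kappa)=\Delta\big(\Phi_\ep(u)-\kappa z^\kappa\big)
\end{equation}
in the sense of distributions in $(0,T)\times D$. Put
$H=\|z\|_B+\iota[\Psi_\ep(u_0)]_{C^\gamma}$. Then
$$
[u]_{\ep,\iota}\leq N(1+H)^{1/(1-2\eta)},
$$
where $N$ depends only on $m,D,B,T,\gamma$, and $\eta$.
\end{lemma}

\begin{proof}
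The quantity $S=[u]_{\ep,\iota}$ is finite, because $u$ is Lipschitz and
$\ep>0$. If the lemma is false, there is a sequence of examples for which
\begin{equation}\label{contra}
S\to\infty,\qquad HS^{2\eta-1}\to0 .
\end{equation}
We mostly omit the index of the sequence and pass to subsequences without
comment.

Extend $u$ by zero for $x\notin D$ and by $u_0$ for $t<0$. Inequality
\eqref{semi} remains true, with $(t\wedge s)_+$ in the weight. Indeed, a
negative time can be replaced by zero, and a point outside $D$ by a point
of $\partial D$ on the segment joining $x$ and $y$.

{\em Step 1. Choice of scales.} Take $X=(t,x)$ and $Y=(s,y)$ in
$(0,T]\times\bar D$ such that the left side of \eqref{semi} is positive
and at least half of the right side. We may assume $|u(X)|\geq|u(Y)|$. Put
$$
\lambda=(\ep^2+u^2(X))^{1/2},\quad\kappa=\lambda^{m-1},\quad
\rho=\rho_\kappa(X,Y),\quad\tau=\rho^2/\kappa,
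$$
$$
\bar t=\iota+t\wedge s,\qquad L=S\bar t^{-b},\qquad
\ell=L\rho^\gamma\kappa^{-1/2}.
$$
Then $L\geq S(T+1)^{-b}\to\infty$ and
\begin{equation}\label{half}
\ell/2\leq|u(X)-u(Y)|\leq2|u(X)|\leq2\lambda .
\end{equation}
Comparing $X$ with a boundary point at the same time, we find that
$\kappa^{1/2}|u(X)|\leq NL$. This implies $\lambda^n\leq NL$. By
\eqref{half} it also implies $L\rho^\gamma=\kappa^{1/2}\ell\leq NL$.
Since $(m-1)/n=1/b<2$, we obtain
\begin{equation}\label{scales}
\rho\leq N,\qquad\kappa\leq NL^2 .
\end{equation}
Again by \eqref{half}, $L\rho^\gamma\leq4\lambda^n=4\kappa^b$. Therefore
\begin{equation}\label{time}
\tau\leq N\rho^{2-\gamma/b}L^{-1/b}\leq N\bar tS^{-1/b},
\qquad\text{and so}\quad\tau/\bar t\to0 .
\end{equation}

{\em Step 2. Compactness.} For $t'\leq0$ and $x'\in\bR^d$ define
$$
v_j(t',x')=\ell^{-1}\big(u(t\vee s+\tau t',\,x+\rho x')-u(X)\big),
$$
$$
A_j(r)=\kappa^{-1}a_\ep(u(X)+\ell r)=a_{\ep/\lambda}(c_j+\theta_jr),
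\qquad c_j=u(X)/\lambda,\quad\theta_j=\ell/\lambda .
$$
We have $\theta_j\leq4$ and $(\ep/\lambda)^2+c_j^2=1$. We may assume that
$(\ep/\lambda,c_j,\theta_j)\to(\ep_*,c,\theta)$. Then $A_j$ converges
locally uniformly to $A(r)=a_{\ep_*}(c+\theta r)$, and $A(0)=1$.

By \eqref{time}, the weight in \eqref{semi} equals $(1+o(1))\bar t^b$ on
bounded sets of $(t',x')$. So, uniformly for $P,P'$ in bounded sets,
\begin{equation}\label{resc}
\begin{gathered}
k^{1/2}|v_j(P)-v_j(P')|\leq(1+o(1))\rho_k^\gamma(P,P'),\\
\text{where}\quad k=A_j(v_j(P))\vee A_j(v_j(P')).
\end{gathered}
\end{equation}
The points $X$ and $Y$ correspond to points of $[-1,0]\times\bar B_1$.
At the first of them $v_j=0$, and at the second $|v_j|\geq1/2$. If we take
the first one as $P'$, then $k\geq1$. Since $\gamma<1$, on bounded sets
and for large $j$ we get
\begin{equation}\label{growth}
|v_j(t',x')|\leq2\big(|x'|+\sqrt{|t'|+1}\,\big)^\gamma .
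\end{equation}
In particular, $k$ in \eqref{resc} is locally bounded. If $\theta=0$, then
$k\to1$ locally uniformly. If $\theta>0$, we use
$k\geq(\theta_j|v_j(P)-v_j(P')|/2)^{m-1}$. In both cases \eqref{resc}
gives local equicontinuity. Hence $v_j$ converges locally uniformly to a
{\em nonconstant\/} continuous function $v$ on $(-\infty,0]\times\bR^d$.
It satisfies \eqref{growth} and \eqref{resc}, with $A$ in place of $A_j$
and without $o(1)$.

Since $\rho\leq N$ and $\partial D$ is smooth, the domains $(D-x)/\rho$
converge to a domain $G$. It is either $\bR^d$, or a half-space, or a
translated dilation of $D$. If $G\neq\bR^d$, then outside $G$ the function
$v$ equals the constant $v^*=-\lim c_j/\theta_j$, and $c+\theta v^*=0$.
In that case $A(v^*+\cdot)$ is even.

{\em Step 3. The noise disappears.} Take $\kappa'\in2^{\bZ}$ with
$\kappa\leq\kappa'<2\kappa$, and put
$$
y_j(t',x')=\ell^{-1}\big(z^{\kappa'}(t\vee s+\tau t',\,x+\rho x')
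-z^{\kappa'}(t\vee s,x)\big).
$$
Let $(t',x')$ belong to a fixed bounded set, with $x+\rho x'\in D$. Since
$\rho\leq N$, the segment joining the two arguments of $z^{\kappa'}$ can be
split into boundedly many pieces of $\rho_{\kappa'}$-length at most
$1\wedge\rho$. By \eqref{scales} and \eqref{contra},
$$
|y_j|\leq\frac{NH(1+\kappa)^\eta\rho^\gamma}{\kappa^{1/2}\ell}
=\frac{NH(1+\kappa)^\eta}{L}\leq NHL^{2\eta-1}\to0 .
$$
Let $F_j(r)=\int_0^rA_j$ and $F(r)=\int_0^rA$. In the new variables
equation \eqref{sub}, with $\kappa'$ in place of $\kappa$, reads
$$
\partial_{t'}(v_j-y_j)=\Delta\big(F_j(v_j)-(\kappa'/\kappa)y_j\big),
\qquad t'>t_j:=-(t\vee s)/\tau .
$$
If $t_j\to-\infty$, we conclude that
\begin{equation}\label{limit}
\partial_{t'}v=\Delta F(v)\quad\text{in }(-\infty,0)\times G
\end{equation}
in the sense of distributions. By \eqref{time} this is always so when
$\iota=0$.

Suppose that $\iota=1$ and $t_j\to t_\infty>-\infty$. For $t'\leq t_j$ the
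function $v_j$ is the rescaled initial value. By \eqref{elem}, at such
times it satisfies \eqref{resc} with $1+o(1)$ replaced by $NH/L$, which
tends to zero. So $v$ is constant for $t'\leq t_\infty$. It satisfies the
equation for $t'>t_\infty$ and is continuous. Therefore \eqref{limit}
holds in this case as well.

{\em Step 4. The limit is constant.} First let $G$ be bounded. Comparing
with a boundary point in \eqref{resc} shows that $v$ is bounded. Put
$\tilde v=v-v^*$ and $f=F(v)-F(v^*)$. Both vanish on $\partial G$, and
$f\tilde v>0$ wherever $\tilde v\neq0$. By Lemma \ref{lemma energy}, for
every $r<0$,
$$
\int_r^0(f,\tilde v)\,dt'\leq\tfrac12\|\tilde v_r\|_{-1}^2\leq N .
$$
Hence $(f_r,\tilde v_r)\to0$ along a sequence $r\to-\infty$. Along it
$\tilde v_r\to0$ boundedly in measure, and so in $H^{-1}$. The same
inequality then gives $\tilde v\equiv0$, a contradiction.

If $G$ is a half-space, we extend $v-v^*$ from $G$ as an odd function.
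The function $F(v^*+\cdot)-F(v^*)$ is odd. Apply the Schwarz reflection
principle to $\int_r^{t'}(F(v)-F(v^*))$, which is continuous, vanishes on
$\partial G$, and has Laplacian $v_{t'}-v_r$. This shows that the
extension satisfies \eqref{limit} in the whole space. Reflection changes
only the constants in the growth bounds used below. So it is enough to
consider $G=\bR^d$.

If $\theta=0$, then \eqref{limit} is the heat equation. By \eqref{growth}
and the interior gradient estimate, $v$ is constant.

If $\theta>0$, then $h=c+\theta v$ solves
$\partial_{t'}h=\Delta\Phi_{\ep_*}(h)$. Where $|h|\geq2$, inequality
\eqref{resc}, with the same $P'$ as in \eqref{growth}, gives
$$
|h|^n\leq N\big(|x'|+|h|^{(m-1)/2}\sqrt{|t'|+1}\,\big)^\gamma .
$$
Let $\alpha=\gamma/n$. Then $\alpha<\alpha_*$ and
$\alpha(m-1)=\gamma/b<2$. On $C_R$, $R\geq1$, the ratio
$\chi=|h|/R^\alpha$ therefore satisfies
$\chi^n\leq N+N\chi^{\gamma(m-1)/2}$. Since $\gamma(m-1)/2<n$, we get
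$\chi\leq N$. By Lemma \ref{lemma liouville}, $h$ is constant.

In every case we have contradicted Step 2.
\end{proof}

\section{Proof of Theorem \ref{theorem main}}\label{section proof}

Choose $\eta\in(0,1/2)$ with $1/(1-2\eta)\leq1+\delta$, and take
$z^\kappa$ from Lemma \ref{lemma heat}. Let $B'$ be the
$1$-neighborhood of $B$. We first write \eqref{main} without stochastic
integrals.

By Green's formula, for continuous $f$, the pairing of $f$ with the
measure $\Delta(e_kI_D)$ equals $-\mu_k(f-\Pi f,e_k)$. Test \eqref{heat},
for $\kappa=1$, with mollifications of $e_kI_D$. These converge in $L_q$,
and $z^1$ is continuous, so we may pass to the limit. Subtracting the
result from \eqref{weak} with $\phi=e_k$, we find that almost surely
\begin{equation}\label{path}
u-z^1=u_0+\Delta_D\int\big(\Phi(u)-z^1+\Pi z^1\big).
\end{equation}
By \eqref{heat}, almost surely the distribution
$(\partial_t-\kappa\Delta)z^\kappa$ on $\bR^{d+1}$ is the same for all
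$\kappa\in2^{\bZ}$. From now on we fix $\omega$ for which these two
statements hold, $\|z\|_{B'}<\infty$, and $u\in L_{m+1}$.

Take a nonnegative $\zeta\in C_0^\infty((0,1)\times B_1)$ with unit
integral. For $\ep\in(0,1]$ let $z^{\kappa,\ep}$ be the convolution of
$z^\kappa$ with $\ep^{-d-1}\zeta(t/\ep,x/\ep)$. The seminorm $\|\cdot\|_B$
of the mollified family is at most $\|z\|_{B'}$. The function
$$
f^\ep=(\partial_t-\kappa\Delta)z^{\kappa,\ep}
$$
is smooth, vanishes near $t=0$, and does not depend on $\kappa$.

Next we approximate the initial value. In case (i) put $\iota=0$ and take
any $u_0^\ep\in C_0^\infty(D)$ converging to $u_0$ in $H^{-1}$. In case
(ii) put $\iota=1$ and $U=\Psi_0(u_0)$, extended by zero outside $D$.
Mollifying $(U-\ep)_+-(U+\ep)_-$ on a sufficiently small scale, we get
$U^\ep\in C_0^\infty(D)$ such that $U^\ep\to U$ uniformly and
$[U^\ep]_{C^\gamma}\leq K$. Then we set $u_0^\ep=\Psi_\ep^{-1}(U^\ep)$.
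These functions belong to $C_0^\infty(D)$ and tend to $u_0$ uniformly.

Let $u^\ep$ be the classical solution of
$$
\partial_tu^\ep=\Delta\Phi_\ep(u^\ep)+f^\ep
$$
with initial value $u_0^\ep$ and zero lateral data. It satisfies
\eqref{sub} with $z^{\kappa,\ep}$ for every $\kappa$. By Lemma
\ref{lemma apriori},
\begin{equation}\label{final}
[u^\ep]_{\ep,\iota}\leq N(1+\|z\|_{B'}+\iota K)^{1+\delta},
\end{equation}
where $N$ is independent of $\ep$, $\omega$, and $u_0^\ep$.

By Lemma \ref{lemma energy} (ii), equation \eqref{path} also holds with
$u^\ep,u_0^\ep,\Phi_\ep,z^{1,\ep}$ in place of $u,u_0,\Phi,z^1$. Since
$z^{1,\ep}\to z^1$ uniformly on $[0,T]\times\bar D$, Lemma
\ref{lemma stab} shows that $u^\ep\to u$ in $L_{m+1}$.

By \eqref{final} and \eqref{cons}, the functions $u^\ep$ are bounded and
equicontinuous on $[t_0,T]\times\bar D$ for each $t_0>0$. If $\iota=1$,
this is true for $t_0=0$ as well. Hence they converge uniformly on these
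sets to a continuous version of $u$, which vanishes on $\partial D$.
Passing to the limit in \eqref{semi}, we see that $[u]_{0,\iota}$ is
bounded by the right side of \eqref{final}. Both assertions now follow
from Lemma \ref{lemma heat}, applied with the exponent $p(1+\delta)$. \qed

\end{document}
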